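# The sample complexity of Wasserstein barycenters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how well an unregularized Wasserstein barycenter can be estimated from $n$ random measures on $[0,1]^d$, each observed through $N$ samples. We assume only that a fixed fraction of the measures have bounded density. For every $d\ge2$ and $p\ge1$, the minimax risk in $W_p^p$ is $n^{-1/2}+N^{-1/\max(d,4)}$, and the plug-in estimator attains it. The term $n^{-1/2}$ is exact: empirical barycenters converge at the parametric rate in $W_1$, but in general only at rate $n^{-1/4}$ in $W_2$. The slow rate already occurs for ten smooth positive densities on ellipsoids. This disproves the central limit theorem conjectured by Agueh and Carlier.

## 1. Introduction

Fix $d\ge2$ and $\Omega=[0,1]^d$. A *population* is a Borel probability measure $P$ on the space $\mathcal P(\Omega)$ of probability measures on $\Omega$. A *barycenter* $b_P$ of $P$ [1] is a minimizer of
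$$F_P(\nu)=\int \ell_\mu(\nu)\,dP(\mu),\qquad \ell_\mu(\nu)=\tfrac12W_2^2(\mu,\nu).$$

Dvurechensky, Dvinskikh, Gasnikov, Uribe and Nedić [9] compute barycenters of continuous measures held by agents who can only sample from them. Their guarantee concerns the objective value of an entropy-regularized problem on a fixed finite support. We address the underlying question: *how many measures, and how many samples from each, determine the true barycenter to a given accuracy?*

Draw $\mu_1,\dots,\mu_n$ independently from $P$. From each $\mu_i$ observe $N$ independent points, with empirical measure $\hat\mu_i$. Let $b_n$ be any measurably chosen barycenter of $\frac1n\sum_i\delta_{\mu_i}$. Put $d_*=\max(d,4)$.

### Previous results

- Under assumptions on the marginals alone, Carlier, Delalande and Mérigot [5] proved $\mathbb E W_2(b_n,b_P)\lesssim n^{-1/30}$. For a fixed finite family observed through samples, they obtained the rate $N^{-1/(3d_*)}$ in $W_2^2$, up to a logarithm when $d=4$. They require a positive fraction of the marginals to have densities bounded above and below on suitably connected domains.
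- Le Gouic, Paris, Rigollet and Stromme [12] proved $\mathbb E W_2^2(b_n,b_P)\lesssim 1/n$. They assume that the Brenier potentials from the unknown barycenter are $\kappa$-strongly convex and $\lambda$-smooth, with $\lambda-\kappa<1$. Li, Zhu and Chen [14] obtain fast rates in $N$, also assuming strong convexity of these potentials. Minimax results for $d=1$ are in [3].
- Mérigot [15] and Ford [10] recently proved sharp stability and coercivity estimates for two-marginal transport from a bounded density. Han and Zhu [11] deduced $1/4$-Hölder stability of multi-marginal maps.
- Agueh and Carlier [2] conjectured that $\sqrt n\,(T_n-\mathrm{id})$ converges in law to a Gaussian in $L^2(b_P)$, where $T_n$ is the optimal map from $b_P$ to $b_n$. They proved special cases. A central limit theorem for regularized barycenters is in [6].

### New results

Let $\mathcal A_M\subset\mathcal P(\Omega)$ be the set of measures with density at most $M$. For $a>0$, let $\mathcal C(a,M)$ be the class of populations with $P(\mathcal A_M)\ge a$. Put
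$$r_N=N^{-2/d_*}\quad(d\ne4),\qquad r_N=N^{-1/2}\log(2N)\quad(d=4).$$

**Theorem 1 (parametric rate).** Every $P\in\mathcal C(a,M)$ has a unique barycenter, and
$$\mathbb E\,W_1^2(b_n,b_P)\le \frac{32\,d^5M^2}{a^2\,n}.$$
If $\hat b$ minimizes $\frac1n\sum_i\ell_{\hat\mu_i}$ to within $\eta\ge0$, then
$$\mathbb E\,W_1^2(\hat b,b_P)\le C_{d,a,M}\,(n^{-1}+r_N+\eta).$$

Define the minimax risk
$$\mathcal R_p(n,N)=\inf_{\tilde b}\ \sup_{P\in\mathcal C(a,M)}\mathbb E\,W_p^p(\tilde b,b_P),$$
where $\tilde b$ ranges over all estimators based on the $n$ groups of $N$ points.

**Theorem 2 (minimax rate).** Let $1\le p<\infty$, $0<a\le\frac12$ and $M\ge M_0(d)$. For all $n,N\ge1$,
$$c\left(n^{-1/2}+\frac{N^{-1/d_*}}{\log^{\kappa}(2nN)}\right)\le \mathcal R_p(n,N)\le C\left(n^{-1/2}+\sqrt{r_N}\right).$$
Here $\kappa=\max(2d,\,3p+7)$, and $c,C>0$ depend only on $d,p,a,M$.

For $d\ge5$, a single measure can be learned in $W_2$ at rate $N^{-1/d}$. For a barycenter, the rate in $W_2$ is $n^{-1/4}+N^{-1/(2d)}$, up to logarithms.

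**Theorem 3 (the Agueh–Carlier conjecture fails).** For every $d\ge2$ there is a population $P$ on ten measures, each with a $C^\infty$ strictly positive density on a closed solid ellipsoid, such that:

1. the support of $b_P$ is disconnected;
2. $\mathbb E\,W_p^p(b_n,b_P)\asymp n^{-1/2}$ as $n\to\infty$, for every $p\ge1$;
3. $\|\sqrt n\,(T_n-\mathrm{id})\|^2_{L^2(b_P)}=nW_2^2(b_n,b_P)\to\infty$ in probability.

Santambrogio and Wang [16] had shown that barycenters can lose convexity of the support. Theorem 3 shows that they can lose connectedness. It also shows that smoothness of the marginals cannot replace the hypotheses on the potentials in [12].

A weaker central limit theorem does hold generically.

**Proposition 4.** Fix finitely many measures on $\Omega$, at least one of bounded density. For Lebesgue-almost every choice of population weights and all $f_1,\dots,f_r\in C^1(\Omega)$, the vector $\big(\sqrt n\int f_j\,d(b_n-b_P)\big)_{j\le r}$ converges in law to a centered Gaussian.

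The upper bounds follow from the coercivity estimate of [15, 10], read as strong convexity in the $W_1$ norm, together with a leave-one-out argument. Most of the work lies in the three constructions of Sections 3, 5 and 6.

The lower bounds in $N$ use populations that give weight $1/2$ to discrete measures. We do not claim that the exponent of $N$ is optimal when all marginals are smooth, and we do not determine the logarithmic factors.

### Standard facts

We use Kantorovich duality, Brenier's theorem, monotonicity of supports of optimal plans, and the following two facts.

**(F1)** Let $b$ be a barycenter of $\sum_i\omega_i\delta_{\mu_i}$. Glue optimal plans to obtain $Y\sim b$ and $X_i\sim\mu_i$. Then $Y=\sum_i\omega_iX_i$ almost surely, since otherwise the law of the right side would have smaller cost. By compactness, each $y\in\operatorname{supp}b$ equals $\sum_i\omega_ix_i$, with $(x_i,y)$ in the support of the $i$th plan.

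**(F2)** On a compact set, as marginals and weights converge, limits of barycenters are barycenters and limits of optimal plans are optimal.

Barycenters lie in the convex hull of the supports and commute with translations and dilations. We may therefore build examples in $\mathbb R^d$ and rescale them into $\Omega$.

## 2. Upper bounds

Put $\alpha=1/(4d^2M)$. The next lemma is a form of the coercivity estimates of Mérigot [15] and Ford [10]. We give a direct proof with a constant polynomial in $d$.

**Lemma 5.** Let $\mu\in\mathcal A_M$ and $\nu_s=(1-s)\nu_0+s\nu_1$, with $0<s<1$. Then
$$(1-s)\ell_\mu(\nu_0)+s\ell_\mu(\nu_1)-\ell_\mu(\nu_s)\ge\alpha s(1-s)W_1^2(\nu_0,\nu_1).$$

*Proof.* Take a Brenier potential from $\mu$ to $\nu_s$ of the form $\phi(x)=\max_{y\in\Omega}(\langle x,y\rangle-\psi(y))$, defined on all of $\mathbb R^d$. Its subgradients lie in $\Omega$. Let
$$G(x,y)=\phi(x)+\phi^*(y)-\langle x,y\rangle,$$
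and let $G_i$ be the integral of $G$ against an optimal plan between $\mu$ and $\nu_i$. By duality, the left side of the lemma equals $(1-s)G_0+sG_1$.

For $t>0$ put $\Delta_j(x)=\phi(x+te_j)+\phi(x-te_j)-2\phi(x)$. Test the supremum defining $\phi^*(y)$ at $x\pm te_j$. By convexity, at every differentiability point $x$,
$$t\,|y_j-\partial_j\phi(x)|\le G(x,y)+\Delta_j(x).$$
On a line parallel to $e_j$, the integral of $\Delta_j$ is $t^2$ times the total increase of $\partial_j\phi$, so it is at most $t^2$. Hence $\int\Delta_j\,d\mu\le Mt^2$.

Since $(\nabla\phi)_\#\mu=\nu_s$, summing over $j$ gives $W_1(\nu_i,\nu_s)\le d\,(G_i/t+Mt)$. Optimizing $t$ gives $G_i\ge\alpha W_1^2(\nu_i,\nu_s)$. Finally, $W_1$ is induced by a norm, so $W_1(\nu_0,\nu_s)=sW_1(\nu_0,\nu_1)$ and $W_1(\nu_1,\nu_s)=(1-s)W_1(\nu_0,\nu_1)$. ∎

Every $\ell_\mu$ is convex under mixtures and satisfies
$$|\ell_\mu(\nu)-\ell_\mu(\nu')|\le\sqrt d\,W_1(\nu,\nu').\tag{1}$$
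Integrate Lemma 5 with $\nu_0=b_P$, divide by $s$, and let $s\to0$. For $P\in\mathcal C(a,M)$ this gives
$$F_P(\nu)-F_P(b_P)\ge a\alpha\,W_1^2(\nu,b_P).\tag{2}$$
In particular, $b_P$ is unique.

For any population $Q$,
$$F_P(b_Q)-F_P(b_P)\le\int\big(\ell_\mu(b_Q)-\ell_\mu(b_P)\big)\,d(P-Q)(\mu).$$
Together with (1) and (2), this yields
$$W_1(b_P,b_Q)\le\frac{\sqrt d}{a\alpha}\,\|P-Q\|_1.\tag{3}$$

### Proof of Theorem 1

We use the leave-one-out argument of [4, 17]. Draw $n+1$ measures, and let $S$ count those in $\mathcal A_M$. Let $b'$ minimize $H=\sum_{i\le n+1}\ell_{\mu_i}$, and let $b^{(i)}$ be $b_n$ computed with $\mu_i$ omitted. By (2), the optimality of $b^{(i)}$, and (1),
$$\alpha S\,W_1^2(b^{(i)},b')\le H(b^{(i)})-H(b')\le\ell_{\mu_i}(b^{(i)})-\ell_{\mu_i}(b')\le\sqrt d\,W_1(b^{(i)},b').$$
Therefore
$$\ell_{\mu_i}(b^{(i)})-\ell_{\mu_i}(b')\le\frac{2d}{\alpha(S+1)}.$$
This also holds when $S=0$, because $0\le\ell_\mu\le d/2$ and $\alpha\le1$.

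Since $S$ is binomial, $\mathbb E(S+1)^{-1}\le1/(an)$. Independence gives $\mathbb E\ell_{\mu_i}(b^{(i)})=\mathbb EF_P(b_n)$. Also $\mathbb EH(b')\le(n+1)F_P(b_P)$. Averaging over $i$, we obtain
$$\mathbb EF_P(b_n)-F_P(b_P)\le\frac{2d}{a\alpha n}.$$
The first claim follows from (2).

For the second claim, duality gives
$$\sup_\nu|\ell_{\hat\mu_i}(\nu)-\ell_{\mu_i}(\nu)|\le2\sup_\phi\Big|\int\phi\,d(\hat\mu_i-\mu_i)\Big|,$$
where $\phi$ ranges over convex $\sqrt d$-Lipschitz functions on $\Omega$. For every $\mu_i$, the last supremum has expectation at most $C_dr_N$. This is the consequence of Bronshtein's entropy bound proved in [7].

Let $S'$ count the indices $i\le n$ with $\mu_i\in\mathcal A_M$. When $S'\ge1$, apply (2) to $\frac1n\sum_i\delta_{\mu_i}$:
$$\mathbb E\big[W_1^2(\hat b,b_n)\mid\mu_1,\dots,\mu_n\big]\le\frac{n}{\alpha S'}\,(\eta+4C_dr_N).$$
We have $\mathbb E[n/S';\,S'\ge1]\le2/a$ and $\mathbb P(S'=0)\le1/(an)$. The triangle inequality finishes the proof. ∎

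Since $W_p^p\le d^{(p-1)/2}W_1$, the upper bound of Theorem 2 follows.

### Proof of Proposition 4

Write $b_\omega$ for the barycenter with weights $\omega$. By (3), the map $\omega\mapsto\int f\,db_\omega$ is locally Lipschitz on the open simplex, with constant proportional to $\|f\|_{C^1}$.

By Rademacher's theorem, at almost every $\omega$ this map is differentiable for all $f$ in a countable dense subset of $C^1(\Omega)$. The Lipschitz bound extends differentiability at such $\omega$ to every $f\in C^1(\Omega)$. Now apply the delta method to the multinomial empirical weights. ∎

### Consequences for the setting of [9]

Let $P\in\mathcal C(a,M)$ be uniform on the measures of $m$ agents.

By Theorem 1, expected $W_1$ error $\delta$ is achieved if $O(\delta^{-2})$ randomly chosen agents each broadcast $\tilde O(\delta^{-d_*})$ samples. These numbers do not depend on $m$.

Inequality (2) also converts objective guarantees into distance guarantees. Suppose the measures have finite entropy. Let $\mathcal G$ be the grid of mesh $h$ in $\Omega$, with $1/h$ an integer. Let $\nu$ be an $\eta$-minimizer on $\mathcal G$ of the averaged $\gamma$-regularized objective of [9], with cost $\frac12|x-y|^2$. Then
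$$W_1^2(\nu,b_P)\le\frac{4d^2M}{a}\Big(\eta+\gamma\log|\mathcal G|+\frac{dh^2}{8}\Big).$$
Indeed, up to a constant, the regularizer is $-\gamma$ times a conditional entropy in $[0,\log|\mathcal G|]$. Unbiased random rounding of $b_P$ to $\mathcal G$ increases $F_P$ by at most $dh^2/8$.

## 3. Smooth marginals with a disconnected barycenter

We construct a barycenter with a gap across which mass moves when the weights change. We begin with marginals on segments, a degenerate situation related to [8], and then thicken them.

### Step 1: marginals on segments

For $s\in\{-2,\dots,2\}$ put
$$v_s=se_1+e_2,\qquad t_s(y)=\langle v_s,y\rangle,\qquad\lambda_s=\tfrac1{16}\tbinom4{s+2}.$$
Then
$$\sum_s\lambda_st_s^2=y_1^2+y_2^2,\qquad\sum_s(-1)^s\lambda_st_s^4=\tfrac32y_1^4,\qquad t_1^2+t_{-1}^2-2t_0^2=2y_1^2.$$
So there are univariate polynomials $q_s$ with $\sum_s\lambda_sq_s(t_s)=(y_1^2-1)^2$.

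Set $h_s(t)=t^2/2-\varepsilon q_s(t)$. Fix $\varepsilon>0$ so small that $h_s''>0$ on $[-50,50]$ and $|h_s'|\le6$ on $[-5,5]$. Then
$$w(y):=\tfrac12|y|^2-\sum_s\lambda_sh_s(t_s(y))=\varepsilon(y_1^2-1)^2+\tfrac12\sum_{j\ge3}y_j^2.$$

For $0<m<1$, let $\nu^m$ spread mass $m$ uniformly on $e_1+[-3,3]e_2$ and mass $1-m$ uniformly on $-e_1+[-3,3]e_2$. Define
$$U_s(y)=h_s'(t_s(y))v_s,\qquad \mu_s^m=(U_s)_\#\nu^m,\qquad P^m=\sum_s\lambda_s\delta_{\mu_s^m}.$$
The images of the two segments overlap. The support of $\mu_s^m$ is therefore the single segment
$$I_s=h_s'(J_s)v_s,\qquad J_s=[-3-|s|,\,3+|s|].$$

All measures in this section lie in the ball of radius 20 about the origin, where $|t_s|<50$. For $y$ in that ball and $x=\xi v_s\in I_s$,
$$\langle x,y\rangle\le h_s(t_s(y))+h_s^*(\xi),$$
where the conjugate is taken over $[-50,50]$. Equality holds exactly when $x=U_s(y)$. Summing over $s$ gives
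$$F_{P^m}(\nu)\ge F_{P^m}(\nu^m)+\int w\,d\nu.$$

Thus every barycenter of $P^m$ is supported in $\{y_1=\pm1\}$, and its optimal plans are supported on the graphs $x=U_s(y)$. By (F1), all these barycenters have the same mean. Each therefore gives mass $m$ to $\{y_1=1\}$.

### Step 2: thickening

For $k\ge3$ and $j\in\{0,1\}$, put $m_{k,j}=\frac12+\frac jk$. Take a solid ellipsoid that contains $I_s$ and lies in its $1/k$-neighborhood. Choose a smooth strictly positive probability density $\mu_{k,s,j}$ on it, within $W_2$-distance $1/k$ of $\mu_s^{m_{k,j}}$.

By (F2) and Step 1, we can make the approximation so close that
$$\text{the barycenter of }\textstyle\sum_s\lambda_s\delta_{\mu_{k,s,j}}\text{ gives }\{y_1>\tfrac12\}\text{ a mass within }\tfrac1{3k}\text{ of }m_{k,j}.\tag{4}$$

Let $O_k$ be the set of strictly positive probability vectors $\omega=(\omega_{s,j})$ with $|\omega_{s,0}+\omega_{s,1}-\lambda_s|<1/k$ for all $s$. It is convex and relatively open. Let $b_{k,\omega}$ be the barycenter of $\sum_{s,j}\omega_{s,j}\delta_{\mu_{k,s,j}}$.

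### Step 3: the gap persists

*For all large $k$ and all $\omega\in O_k$, the support of $b_{k,\omega}$ misses the slab $\{\frac14\le y_1\le\frac34\}$.*

Suppose not. Along a sequence $k\to\infty$, take support points in the slab and decompose them by (F1). Pass to a subsequence on which the points, weights, barycenters and optimal plans all converge. We obtain a point of the slab
$$y=\sum_{s,j}\omega_{s,j}x_{s,j},\qquad x_{s,j}=h_s'(\tau_{s,j})v_s,\quad\tau_{s,j}\in J_s,$$
with $\omega_{s,0}+\omega_{s,1}=\lambda_s$.

By (F2), the limit barycenter is a barycenter of $P^{1/2}$, and the limit plans are optimal. Every support point $(x',y')$ of a limit plan is a limit of support points of the approximating plans. Monotonicity therefore gives $\langle x_{s,j}-x',\,y-y'\rangle\ge0$.

By Step 1, $x'=U_s(y')$, and $x'$ ranges over all of $I_s$. Since $h_s'$ is strictly increasing,
$$(\tau_{s,j}-t)(t_s(y)-t)\ge0\qquad\text{for all }t\in J_s.$$
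Hence $\tau_{s,j}$ is the point $\tau_s$ of $J_s$ nearest to $t_s(y)$. With $\kappa_s=h_s'(t_s(y))-h_s'(\tau_s)$, the formula for $y$ becomes
$$\nabla w(y)=-\sum_s\lambda_s\kappa_sv_s.$$

Because $|y_1|\le1$, the inequality $\kappa_s>0$ forces $y_2>3$, and $\kappa_s<0$ forces $y_2<-3$. So all nonzero $\kappa_s$ have the same sign. The second coordinate of the last equation reads $\sum_s\lambda_s\kappa_s=0$, so all $\kappa_s$ vanish. Then $\nabla w(y)=0$, which forces $y_1\in\{-1,0,1\}$. This is a contradiction.

### Step 4: mass crosses the gap

Fix such a $k$ and drop it from the notation. Let $f$ be a Lipschitz function equal to 0 on $\{y_1\le\frac14\}$ and to 1 on $\{y_1\ge\frac34\}$. Put $g(\omega)=\int f\,db_\omega$.

By (3), applied after rescaling, $g$ is Lipschitz on the closed simplex. Also by (3), $b_\omega$ gives no mass to the open slab when $\omega\in\overline O$. The two weight vectors in (4) lie in $\overline O$ and give different values of $g$. So $g$ is not constant on $O$.

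By Rademacher's theorem and convexity of $O$, there is $\omega\in O$ at which $g$ has a nonzero gradient along the simplex. Let $P$ have these weights. Then $0<g(\omega)<1$, so the support of $b_P$ is disconnected. For every $\omega'\in O$, the gap gives
$$W_p^p(b_\omega,b_{\omega'})\ge2^{-p}|g(\omega)-g(\omega')|.\tag{5}$$

The empirical weights $\hat\omega$ lie in $O$ with probability tending to one. By the delta method, $\sqrt n\,(g(\hat\omega)-g(\omega))$ converges to a nondegenerate Gaussian. With (5), this proves part 3 of Theorem 3 and the lower bound in part 2. The upper bound in part 2 follows from Theorem 1. ∎

### The minimax lower bound in $n$

We use Le Cam's two-point bound. If $P_+,P_-\in\mathcal C(a,M)$ induce data laws at total variation distance at most $1/2$, then
$$\mathcal R_p(n,N)\ge2^{-p-2}\,W_p^p(b_{P_+},b_{P_-}).\tag{6}$$

Take the weights $\omega$ and $\omega'=\omega+cn^{-1/2}\nabla g(\omega)$, with $c$ small. Their $\chi^2$ divergence is $O(c^2/n)$, so (6) applies for every $N$. By (5), $\mathcal R_p(n,N)\ge c'n^{-1/2}$, provided $M$ bounds the ten rescaled densities.

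## 4. Tools for the lower bounds in $N$

The next lemma lets us identify barycenters exactly.

**Lemma 6.** Let $\rho$ be a compactly supported probability measure. Let $\lambda_i>0$ be finitely many weights summing to one, let $S_i\subset\mathbb R^d$ be finite sets, and let $g_i:S_i\to\mathbb R$. Suppose that measurable maps $y(x)\in\mathbb R^d$ and $z_i(x)\in S_i$ minimize
$$\Phi_x(y,z)=|y-x|^2+\sum_i\lambda_i\big(|y-z_i|^2+g_i(z_i)\big)$$
for $\rho$-almost every $x$. Then $y_\#\rho$ is a barycenter of
$$P=\tfrac12\delta_\rho+\tfrac12\sum_i\lambda_i\delta_{(z_i)_\#\rho}.$$
Moreover, $y(x)=\frac12\big(x+\sum_i\lambda_iz_i(x)\big)$.

*Proof.* Put $\Gamma=\sum_i\lambda_i\int g_i(z_i(x))\,d\rho(x)$. Given $\nu$, glue optimal plans to obtain $Y\sim\nu$, $X\sim\rho$ and $Z_i\sim(z_i)_\#\rho$. Then
$$4F_P(\nu)+\Gamma=\mathbb E\,\Phi_X(Y,Z)\ge\int\min\Phi_x\,d\rho\ge4F_P(y_\#\rho)+\Gamma.$$
The formula for $y(x)$ follows by minimizing the quadratic in $y$. ∎

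We also need two priors with matching moments, a standard device used in a related problem in [18]. Let $k\ge3$ be odd and put $l_0=(k+1)/2$. Condition the $\mathrm{Binomial}(k,\frac12)$ law on being even or on being odd.

The difference of these two laws is $\pm2^{1-k}(-1)^l\binom kl$, a multiple of the $k$th finite difference. So they agree on polynomials of degree less than $k$. The map $l\mapsto k-l$ exchanges them. Using $\sum_{l\le r}(-1)^l\binom kl=(-1)^r\binom{k-1}r$, we can label them $\pi_+,\pi_-$ so that, for $\sigma=\pm1$,
$$\sum_l\pi_\sigma(l)\operatorname{sgn}(k/2-l)=\sigma\beta,\qquad\beta=2^{1-k}\binom{k-1}{(k-1)/2}\in[1/k,1].\tag{7}$$

In the next two sections, $\Lambda=\log(2nN)$, and $c_0>0$ is a sufficiently small constant depending only on $d$. Constants in $O(\cdot)$ depend only on $d$, and not on $c_0$. Both constructions put thin pieces of a bounded density where two assignments are nearly tied, as in the instability examples of [13].

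## 5. The lower bound $N^{-1/4}$

A change of mass somewhat smaller than $N^{-1/2}$ cannot be detected. We amplify such a change to about $N^{-1/4}$ through a chain of marginal constraints, each stage of which doubles it.

We work in the plane first. Let $K=\lceil\frac14\log_2N\rceil+1$, and let $k$ be the least odd integer with $k\ge\log_2n+3$. Put
$$\varepsilon=\frac{c_0}{kK},\qquad\tau=\varepsilon\beta\,2^{-K-3},\qquad\delta=\frac{\varepsilon\tau}{2^KK^2}.$$
We define a population $P_\sigma$ for each $\sigma=\pm1$.

### Points and lines

The *chain points* are
$$A_j=(0,6j)\quad(0\le j\le K),\qquad B_j=(2,6j),\quad B_j'=(3,6j)\quad(1\le j\le K).$$
The *auxiliary points* are $R_l=(10,(l-l_0)/k)$, for $1\le l\le k$ with $l\ne l_0$.

For $1\le j\le K$, stage $j$ has three *chain lines*: the oblique lines $A_{j-1}B_j$ and $A_{j-1}B_j'$, and the horizontal line through $A_j,B_j,B_j'$. For each $l\in\operatorname{supp}\pi_\sigma$ there is also an *input line* $y_2=(l-k/2)/k$.

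Write line $i$ as $\langle u_i,y\rangle=o_i$, with $u_i\in\{(0,1),(-2,1),(-3,1)\}$. Note that $\langle u_i,u_{i'}\rangle\ge1$ for all $i,i'$. There are no incidences other than those listed, and $|\langle u_i,e\rangle-o_i|\ge1/(2k)$ whenever a chain or auxiliary point $e$ is not on line $i$. Let $I(e)$ be the set of lines through $e$.

Give the lines the following parameters.

| Line $i$ | $\lambda_i$ | $\varepsilon_i$ | $f_i$ |
|---|---|---|---|
| oblique, stage $j$ | $1/(3K+1)$ | $\varepsilon$ | $-(2^{K-j+2}-2)\tau$ |
| horizontal, stage $j$ | $1/(3K+1)$ | $\varepsilon$ | $(2^{K-j+2}-3)\tau$ |
| input $l$ | $\pi_\sigma(l)/(3K+1)$ | $\varepsilon\pi_\sigma(l)/4$ | $0$ |

Then $|f_i|\le\varepsilon/4$, and
$$\sum_{i\in I(e)}f_i=\begin{cases}\tau,&e=A_j,\ j\ge1,\\-\tau,&e=B_j\text{ or }B_j',\\4\tau-\varepsilon\beta/2,&e=A_0.\end{cases}\tag{8}$$

### The density $\rho$

For a chain point $e$, set
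$$x_e=e-\sum_{i\notin I(e)}\varepsilon_i\operatorname{sgn}(\langle u_i,e\rangle-o_i)\,u_i,$$
omitting the input lines from the sum when $e=A_0$. Every other chain point lies above all input lines. Hence no $x_e$ depends on $\sigma$.

Let $\rho$ be uniform on each of the following pieces.

- For each chain point $e$, the set of points $x_e+\xi$ with $|\xi|\le\varepsilon/10$ and $|\langle\xi,\sum_{i\in I(e)}u_i\rangle|<\tau$. Its mass is $2^j\delta$ for $e=A_j$, and $2^{j-1}\delta$ for $e=B_j$ or $B_j'$.
- The disc of radius $\varepsilon$ about each $R_l$, with mass $\delta$.
- The square $[10,10+K]\times[-1-K,-1]$, with mass $1/2$. It lies below all lines.
- The square $[-K,0]\times[7K,8K]$, with the remaining mass. It lies above all lines.

The small pieces have total mass less than $1/4$. Each chain piece has area at least a constant times $\varepsilon\tau$. The pieces are disjoint, so $\rho$ has density $O(K^{-2})$.

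### The barycenters

Apply Lemma 6 with atoms $z_i=s_i(\varepsilon_i/\lambda_i)u_i$, where $s_i=\pm1$, and with
$$\lambda_ig_i(z_i)=\varepsilon_is_i(o_i-\sigma f_i).$$
After minimizing over $y$, we have $y=Y/2$, and the signs must maximize
$$J(s)=\tfrac12|Y|^2-\sum_i\varepsilon_is_i(o_i-\sigma f_i),\qquad Y=x+\sum_i\varepsilon_is_iu_i.$$
At a maximizer, reversing one sign cannot increase $J$. This gives
$$s_i(\langle u_i,Y\rangle-o_i+\sigma f_i)>0.$$

We have $|Y-x|=O(c_0/k)$ and $|x_e-e|=O(c_0/k)$. Thus $s_i$ records the side of line $i$ on which the relevant point or square lies. The only exceptions occur when $x$ is in the piece of a chain point $e$ and $i\in I(e)$.

On that piece write $x=x_e+\xi$. Put $\xi'=\xi$ for $e\ne A_0$, and $\xi'=\xi+\sigma\varepsilon\beta e_2/4$ for $e=A_0$. By (7), $Y=e+\xi'+\varepsilon\sum_{i\in I(e)}s_iu_i$. The remaining signs therefore maximize
$$\frac{\varepsilon^2}2\Big|\sum_{i\in I(e)}s_iu_i\Big|^2+\varepsilon\sum_{i\in I(e)}s_i\zeta_i,\qquad \zeta_i=\langle\xi',u_i\rangle+\sigma f_i.$$

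Here $|\zeta_i|<\varepsilon$. If both signs occurred, changing all negative signs to positive would strictly increase this expression, because $\langle u_i,u_{i'}\rangle\ge1$. So all these signs equal $\operatorname{sgn}\sum_i\zeta_i$. By (8) and the definition of the pieces,
$$\text{the common sign is }\sigma\text{ at every }A_j,\text{ and }-\sigma\text{ at every }B_j\text{ and }B_j'.\tag{9}$$
Lemma 6 now defines $P_\sigma$ and identifies its barycenter.

### The populations are indistinguishable

On each chain line, the mass of the $A$-piece equals the total mass of the $B$- and $B'$-pieces. By (9), the marginal associated with that line does not depend on $\sigma$.

All input marginals have the same two atoms. Input $l$ gives the negative atom mass $\theta_l=\frac12+l\delta\le\frac34$. Thus $P_+$ and $P_-$ differ only in the law $\pi_\sigma$ of $l$.

Let $p_\theta$ be the law of $N$ independent Bernoulli($\theta$) variables. The ratio $\partial_\theta^kp_\theta/p_\theta$ is $k!$ times the $k$th elementary symmetric polynomial of $N$ independent centered scores. Each score has variance $1/(\theta(1-\theta))\le9$ for $\theta\in[\frac12,\frac34]$. By Cauchy–Schwarz,
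$$\|\partial_\theta^kp_\theta\|_1\le k!\binom Nk^{1/2}3^k\le(3\sqrt{kN})^k.$$
Since $\pi_+-\pi_-$ is a multiple of the $k$th finite difference,
$$\Big\|\sum_l(\pi_+(l)-\pi_-(l))\,p_{\theta_l}\Big\|_1\le2^{1-k}(3\delta\sqrt{kN})^k\le2^{1-k}.$$
The last step uses $\delta\le\varepsilon^2N^{-1/2}$. The laws of the full data are therefore within total variation distance $n2^{-k}\le1/2$.

### The barycenters are far apart

On the piece of $A_K$ we have $Y=A_K+\xi+\sigma\varepsilon e_2$. On every other piece, $|Y-A_K|\ge1/2$. So a mass $2^K\delta$ of $b_{P_+}$ lies at distance at least $\varepsilon/2$ from the support of $b_{P_-}$.

For $d>2$, take the product of $\rho$ with the uniform law on $[0,K]^{d-2}$ and extend the atoms by zero coordinates. This changes none of the sign computations.

The configuration has diameter $O(K)$. After rescaling into $\Omega$, the density of $\rho$ is $O(1)$, so $P_\pm\in\mathcal C(\frac12,M_0)$ for a suitable $M_0(d)$. By (6),
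$$\mathcal R_p(n,N)\ge c\,2^K\delta\,(\varepsilon/K)^p\ge c'N^{-1/4}\Lambda^{-3p-7}.\tag{10}$$

## 6. The lower bound $N^{-1/d}$

We now hide a small displacement at each of about $N$ lattice sites. These displacements determine the direction of a circulation along the lattice rows. The circulation closes across a macroscopic gap.

Let $L=\lceil N^{1/d}\rceil+1$, and let $k$ be the least odd integer with $k\ge\log_2(4nL^d)$. Put
$$\varepsilon=c_0/k,\qquad\tau=\varepsilon\beta,\qquad\delta=c_0\tau,\qquad q=(\delta/L)^d,\qquad u=e_1+e_2.$$
By (7), $\varepsilon^2\le c_0\tau$. Define thresholds and their midpoints by
$$o_l=\operatorname{sgn}(l-k/2)+\frac{l-k/2}{k}\quad(0\le l\le k),\qquad t_l=\frac{o_{l-1}+o_l}2\quad(1\le l\le k).$$
Thus $1<|o_l|\le3/2$.

### Nodes and the density $\rho$

Write $\mathbb R^d=\mathbb R\times\mathbb R^{d-1}$ and let $\mathcal W=\{10(L+1),10(L+2),\dots,20L\}^{d-1}$. The *nodes* are:

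- the lattice points $(j,w)$, for integers $|j|\le L$ and $w\in\mathcal W$;
- two terminals $V_\pm=(\pm3L,0)$;
- a spare node $-10Le_2$.

Call a lattice node *split* if $|j|<L$. Each $w\in\mathcal W$ defines a directed cycle
$$V_-\to(-L,w)\to\dots\to(L,w)\to V_+\to V_-.$$
All these cycles share their last edge.

Each edge carries a piece of $\rho$, called its *link*, whose center is equidistant from the two endpoints. The measure $\rho$ is uniform on each piece in the following table.

| Piece | Center | Shape | Mass |
|---|---|---|---|
| inner link | $(j+\frac12,w)$, $-L\le j<L$ | cube of side $\delta$ | $q$ |
| end link | $\big(\pm(2L+\lvert w\rvert^2/(4L)),\,w\big)$ | cube of side $\delta$ | $q$ |
| return link | $0$ | box with sides $\delta,\delta L,\dots,\delta L$ | $qL^{d-1}$ |
| filler $l\ne l_0$ of a split node $v$ | $v+2t_le_2$ | cube of side $\delta$ | $q$ |
| spare piece | $-10Le_2$ | ball of radius $L$ | the rest |

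The links and fillers have total mass at most $4k\delta^d<1$. The density of $\rho$ is $O(L^{-d})$, and the configuration has diameter $O(L)$.

### The populations

Let $\theta=(\theta_v)$ be indexed by the split nodes, with independent coordinates of law $\pi_\sigma$. At a split node $v$, the measure $\mu_\theta$ puts mass $\theta_vq$ at $v-\varepsilon u$ and mass $(k-\theta_v)q$ at $v+\varepsilon u$. It puts mass $q$ at each other lattice node, $qL^{d-1}$ at each terminal, and the rest at the spare node. Set
$$P_\sigma=\tfrac12\delta_\rho+\tfrac12\operatorname{Law}(\mu_\theta).$$

Consider $N$ samples from $\mu_\theta$. The law of their node labels depends on neither $\theta$ nor $\sigma$. Given the labels, the probability of any pattern of signs is a product of polynomials in the $\theta_v$. The degree in $\theta_v$ is at most the number of samples at $v$.

By moment matching, the conditional laws for $\sigma=\pm1$ agree unless some split node receives at least $k$ samples. That event has probability at most $2L^d(Nkq)^k\le2L^d2^{-k}$. The full data laws are therefore within total variation distance $2nL^d2^{-k}\le1/2$.

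### Reduction to a choice of one node

Define prices
$$\psi_{(j,w)}=-\sigma\tau j/4,\qquad\psi_{V_\pm}=\mp\sigma\tau L/8,\qquad\psi_{\rm spare}=0.$$
We apply Lemma 6 with the index $\theta$, weighted by its probability. The allowed atoms are the unsplit nodes and the points $v\pm\varepsilon u$ for split $v$. Put $g_\theta(v)=\psi_v$ at unsplit nodes. At split nodes put
$$g_\theta(v+s\varepsilon u)=\psi_v+2s\varepsilon o_{\theta_v}-2\varepsilon^2+2\varepsilon\,\mathbb E_{l\sim\pi_\sigma}|o_l|,\qquad s=\pm1.$$

Let $E_{v,\theta}(y)$ be the minimum of $|y-z|^2+g_\theta(z)$ over the atoms $z$ at node $v$. At a split node the minimizing sign is
$$s=\operatorname{sgn}(\langle y-v,u\rangle-o_{\theta_v}).\tag{11}$$
Averaging over $\theta$ gives
$$\bar E_v(y)=|y-v|^2+\psi_v-2\varepsilon H(\langle y-v,u\rangle)\,\mathbf 1_{v\text{ split}},$$
where $H(t)=\mathbb E_{l\sim\pi_\sigma}(|t-o_l|-|o_l|)$. The function $H$ is 1-Lipschitz. By (7), $H(t)=\sigma\beta t$ on $[-1,1]$. Also $|E_{v,\theta}-\bar E_v|\le6\varepsilon$.

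We claim that, at a minimizer of $\Phi_x$, all indices $\theta$ use the same node. Put
$$m=\min_{y,v}\big(|y-x|^2+\bar E_v(y)\big),$$
so that $\min\Phi_x\le m$. Suppose a minimizer has first component $y$ and some $\theta$ uses node $v$. Three applications of $|E_{v,\theta}-\bar E_v|\le6\varepsilon$ give
$$|y-x|^2+\bar E_v(y)\le m+18\varepsilon.$$
The same expression at $y_0=(x+v)/2$ is at least $m$. Consequently,
$$2|y-y_0|^2-3\varepsilon|y-y_0|\le18\varepsilon.$$
For small $c_0$, this gives $|2y-x-v|<1/2$. Distinct nodes are at distance at least 1, so $y$ determines $v$. This proves the claim.

The common node therefore minimizes $\Psi_v(x)=\min_y\big(|y-x|^2+\bar E_v(y)\big)$. Completing the square and using that $H$ is 1-Lipschitz gives
$$\Psi_v(x)=\tfrac12|x-v|^2+\psi_v-2\varepsilon H\big(\tfrac12\langle x-v,u\rangle\big)\mathbf 1_{v\text{ split}}+O(\varepsilon^2).\tag{12}$$

### Which node is chosen

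First we show that a link chooses an endpoint of its edge, a filler chooses its own node, and the spare piece chooses the spare node. Let $v_0$ be one of these intended nodes and let $v$ be an unintended node. At the center $x^0$ of the piece, define the *excess* as $|x^0-v|^2-|x^0-v_0|^2$.

- For an inner link or a filler, the excess is at least 1 and $|x^0-v_0|\le3$. The excess is therefore at least a constant times $|v-v_0|$. All other contributions to $\Psi_v(x)-\Psi_{v_0}(x)$ are $O(\varepsilon|v-v_0|)$.
- For the right end link of row $w$, take $v_0=(L,w)$. If $v=(L,w')$, the excess is $|w-w'|^2$. Both nodes are unsplit and have the same price, so the only other contribution is $O(\delta|w-w'|)$. For every other unintended node, the excess is at least $L$ and the other contributions are $O(\varepsilon L)$. Left end links are symmetric.
- At every point of the return link or the spare piece, unintended nodes have squared distance larger by at least $L^2$. The other contributions are $O(\varepsilon L)$.

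For small $c_0$, no unintended node is chosen.

Now take the link of an edge $v\to v'$. For an inner link, the prices contribute $-\tau/4$ to $\sigma(\Psi_{v'}-\Psi_v)$. Each split endpoint contributes $\tau/2$, and at least one endpoint is split. For end links and the return link, neither endpoint is split. Hence (12) gives
$$\sigma(\Psi_{v'}-\Psi_v)\ge\begin{cases}\tau/4-O(c_0\tau)&\text{on inner links},\\ \tau L/8-O(c_0\tau L)&\text{on end links and the return link}.\end{cases}$$
Both bounds are positive. So **every link chooses the tail of its edge when $\sigma=+1$, and the head when $\sigma=-1$.**

### The marginals and the barycenters

For either sign, each lattice node receives exactly one link, and each terminal receives mass $qL^{d-1}$.

By Lemma 6, $y=(x+v)/2+O(\varepsilon)$. At a split node, $\langle y-v,u\rangle$ therefore equals $t_l+O(\varepsilon)$ on filler $l$, and $\pm\frac14+O(\varepsilon)$ on the link. Give the link the number $l_0$. Then, on piece $l$, this quantity lies strictly between $o_{l-1}$ and $o_l$.

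By (11), exactly $\theta_v$ of the $k$ pieces choose the atom $v-\varepsilon u$. Thus $(z_\theta)_\#\rho=\mu_\theta$ for every $\theta$, and Lemma 6 gives $b_{P_\sigma}=y_\#\rho$.

The return link is mapped to within $O(\delta L)$ of $(\frac32\sigma L,0)$. Every other piece is mapped into $\{|y_2|\ge5L\}$. So a mass $qL^{d-1}=\delta^d/L$ of $b_{P_+}$ lies at distance at least $L$ from the support of $b_{P_-}$.

After rescaling into $\Omega$, both populations belong to $\mathcal C(\frac12,M_0)$ for a suitable $M_0(d)$. Since $\delta\ge c_0^2/k^2$, inequality (6) gives
$$\mathcal R_p(n,N)\ge c\,\delta^d/L\ge c'N^{-1/d}\Lambda^{-2d}.\tag{13}$$

Together, (10), (13) and the bound in $n$ from Section 3 prove the lower bound of Theorem 2. ∎
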